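\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Competitiveness of path-balanced binary search trees]
{Competitiveness of path-balanced \\ binary search trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Hd}{\operatorname{hd}}
\newcommand{\Lt}{\operatorname{lt}}

\begin{document}

\begin{abstract}
    We show that the path-balance heuristic of Sleator, which rebuilds the
    search path of a binary search tree into a balanced tree after each
    access, is $O(\log \log n \cdot \log \log \log n)$-competitive. No
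    sublogarithmic ratio was known for this heuristic. We encode a search
    tree by the words formed by the subtrees hanging along its paths, and we
    equip these words with an admissibility condition that is conserved when
    letters are merged. The result holds whatever balanced tree is chosen at
    each access. Finally, we obtain ratios polynomial in $\log \log n$ for a
    much weaker notion of balance.
\end{abstract}

\maketitle
{\small \tableofcontents}

\section{Introduction}

A self-adjusting binary search tree stores no balance information and changes
its shape after each access. The best known example is the splay
tree~\cite{ST85}. Such an algorithm is \emph{$f(n)$-competitive} if it serves
every sequence $X$ of accesses to $n$ keys at cost $O(f(n)(\OPT(X) + n))$,
where $\OPT(X)$ is the cost of the best algorithm that knows $X$ in advance.
It is \emph{dynamically optimal} if one can take $f = 1$. Tango trees were
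designed to be $O(\log \log n)$-competitive~\cite{DHIP07}. For the classical
heuristics, sublogarithmic ratios date only from 2026. Splay trees are
$\widetilde{O}(\log \log n)$-competitive~\cite{CHH26}, and the ratio of the
Greedy algorithm was brought down to $2^{O(\sqrt{\log \log n})}$~\cite{GPSW26}
and then to $O(\log \log n)$~\cite{Lew26}.
\smallskip

The most direct self-adjusting rule is to replace the search path by a
balanced tree. This is the \emph{path-balance} heuristic, proposed by Sleator
(see~\cite{Sub96, BR95}). It has been much harder to analyze than splaying,
because it is not local in the sense of~\cite{CGK15}: one access can push a
node down by an unbounded number of levels. Balasubramanian and
Raman~\cite{BR95} bounded its amortized cost by
$O(\log n \log \log n / \log \log \log n)$. Dorfman, Kaplan, Kozma, Pettie and
Zwick~\cite{DKK18} improved this to
$O(\log n \cdot 2^{\log^* n} (\log^* n)^2)$, and to our knowledge no better
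competitive ratio has been published. They observed that path-balance might
even be dynamically optimal, although no bound puts it ahead of a static
balanced tree, whose ratio is $\Theta(\log n)$.
\smallskip

Our goal is to decide whether path-balance has a sublogarithmic competitive
ratio. We prove that it does. From any initial tree, it serves any sequence
$X$ at cost
\begin{equation}
    O\bigl(\log \log n \cdot \log \log \log n \cdot (\OPT(X) + n)\bigr).
\end{equation}
This does not prove dynamic optimality, which remains open for path-balance.
\smallskip

The language of words comes from the work of Giraudo~\cite{Gir12} on balanced binary
trees in the Tamari lattice. There, the subtrees hanging on one side of a path
are read as a \emph{height word}, and a rotation merges two adjacent letters.
An inequality on the letters, called \emph{admissibility}, survives every merge
and thereby controls arbitrarily long sequences of rotations. Our words
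are similar, but heights are replaced by ranks taken from an optimal
tree, and our invariant is quantitative, so that each merge consumes a
fixed amount of it on average.
\smallskip

Several other ingredients have precedents. The view of a restructuring as a
sequence of links comes from pairing heaps~\cite{FSST86}. It is applied to
path-balance in~\cite{DKK18}, together with concave functions of rank
differences. Sinnamon and Tarjan~\cite{ST23} analyze multipass pairing heaps by
comparing the rank of a node with the rank its parent had when they were linked.
Ranks given by an optimal tree of small height, and labels recording the bit
length of a rank difference, belong to the line of work opened
by~\cite{CHH26}; see in particular~\cite{Lew26}. What is new here is a stack of
three labels that loses no unbounded factor from one label to the next, even
though a balanced tree repeats each error on many levels. The proof of the main
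theorem relies on one external result, Theorem~\ref{thm:Height}.
\smallskip

The plan is the following. Section~\ref{sec:Prelim} fixes the model and gives
two estimates on balanced trees. In Section~\ref{sec:Words}, we define rankings
and words, and we describe how an access acts on words.
Section~\ref{sec:Main} constructs the invariant and proves the main result.
Finally, Section~\ref{sec:Other} treats a weaker notion of balance and derives
a finger bound.

\section{Preliminaries} \label{sec:Prelim}

Throughout, $\log$ is the logarithm in base $2$, $\ln$ is the natural
logarithm, and $n \geq 16$.

\subsection{Binary search trees}

A \emph{binary tree} is a leaf, or a node carrying a left subtree $L$ and a
right subtree $R$, in which case we write it $L \wedge R$. Leaves are not
counted as nodes and have height $0$. We denote by $S_u$ the subtree of a tree
$S$ rooted at $u$.

A \emph{search tree} is a binary tree with $n$ nodes. Its nodes carry the
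\emph{keys} $1, \dots, n$ in infix order, and its leaves are numbered
$0, \dots, n$ from left to right. The leaves of a subtree form an interval, and
the leaf $x$ is the leftmost leaf of the right subtree of the node $x$.
\medskip

A \emph{top set} is a nonempty set $Q$ of nodes that contains all ancestors of
its elements. Removing it leaves $|Q| + 1$ \emph{pendant subtrees}, some of
which may be leaves. To \emph{rearrange $Q$ into $S$}, where $S$ is a binary
tree with $|Q|$ nodes, is to graft the pendant subtrees, in the same order, on
the leaves of $S$. The keys of $Q$ still form a top set afterwards.

\begin{Definition}
    An \emph{execution} of a sequence $X = (x_1, \dots, x_m)$ of keys is a
    sequence $R_0, \dots, R_m$ of search trees together with sets
    $Q_1, \dots, Q_m$, such that $Q_t$ is a top set of $R_{t - 1}$ containing
    $x_t$, and $R_t$ is obtained from $R_{t - 1}$ by rearranging $Q_t$. Its
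    \emph{cost} is $\sum_t |Q_t|$. The least cost of an execution of $X$, the
    initial tree being free, is denoted by $\OPT(X)$.
\end{Definition}

Up to a constant factor, this is the usual model in which pointer moves and
rotations have unit cost. We need the simulation theorem of Bose, Collette,
Fagerberg and Langerman, taken with uniform weights, in the following form.

\begin{Theorem}[\cite{BCFL12}] \label{thm:Height}
    There is an absolute constant $c$ such that every sequence $X$ has an
    execution of cost at most $c(\OPT(X) + n)$ in which all trees have height
    at most $c \log n$.
\end{Theorem}

\subsection{Balanced binary trees}

\begin{Definition}
    Let $a \geq 1$. A binary tree is \emph{$a$-balanced} if, for all $h$, each
    of its subtrees of height $h$ has at least $2^{h / a}$ leaves.
\end{Definition}

For example, AVL trees are $2$-balanced, since the least number of leaves of an
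AVL tree at least doubles when the height grows by $2$. This includes the trees
whose levels are all full except possibly the last one. If $L$ and $R$ are
$2$-balanced, then $L \wedge R$ is $3$-balanced. Indeed, if its height is $h$,
it has at least $\max\{2, 2^{(h - 1)/2}\} \geq 2^{h/3}$ leaves.
\medskip

Balance is used only through the next lemma.

\begin{Lemma} \label{lem:Counting}
    Let $S$ be an $a$-balanced tree with $k \geq 1$ nodes, and set
    $\gamma := 5a$.
    \begin{enumerate}[label = {\it (\roman*)}]
        \item \label{item:Sqrt} Give the nodes of $S$ nonnegative weights of
        total $V$, and let $v(S_u)$ be the total weight in $S_u$. Then,
        $\sum_u \sqrt{v(S_u)} \leq \gamma \sqrt{kV}$.
        \item \label{item:Anc} Mark at most $b$ nodes of $S$. For every
        integer $N \geq 1$, the number of nodes $u$ such that $S_u$ contains a
        marked node is at most $bN + 3ak\,2^{-N/a}$.
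    \end{enumerate}
\end{Lemma}
\begin{proof}
    Let $n_h$ be the number of subtrees of height $h \geq 1$. These subtrees
    are pairwise disjoint, so that
    $n_h \leq (k + 1) 2^{-h/a} \leq 2k\,2^{-h/a}$. We shall use
    $\sum_{h \geq 1} 2^{-h/r} = (2^{1/r} - 1)^{-1} \leq r / \ln 2$ for $r > 0$.

    \ref{item:Sqrt}: By the Cauchy--Schwarz inequality, the subtrees of height
    $h$ contribute at most $\sqrt{n_h V}$. The sum over $h$ is at most
    $\sqrt{2kV} \cdot 2a / \ln 2 \leq 5a \sqrt{kV}$.

    \ref{item:Anc}: For each $h \leq N$, at most $b$ subtrees of height $h$
    contain a marked node. Moreover,
    $\sum_{h > N} n_h \leq 2k\,2^{-N/a} \cdot a / \ln 2 \leq 3ak\,2^{-N/a}$.
\end{proof}

\subsection{The path-balance heuristic}

The \emph{search path} of a key $x$ is the top set formed by the node $x$ and
its ancestors.

\begin{Definition}
    An \emph{$a$-balancing access} to $x$ rearranges the search path of $x$
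    into an $a$-balanced tree. Its cost is the number of nodes of the path. An
    execution is \emph{$a$-balancing} if all its accesses are.
\end{Definition}

In the heuristic of Sleator, all levels of the new tree are full except possibly
the last one, so the accesses are $2$-balancing. In the variant
of~\cite{CGK15}, the key $x$ becomes the root and the two sides are balanced
separately, so the accesses are $3$-balancing. We make no assumption on how the
balanced tree is chosen.

\section{Rankings and words} \label{sec:Words}

\subsection{Rankings}

Fix an integer $H \geq 4$.

\begin{Definition}
    A \emph{ranking} is a map $d : \{0, \dots, n\} \to \{1, \dots, H\}$ that
    attains its minimum exactly once on each nonempty interval. We call $d(y)$
    the \emph{rank} of the leaf $y$.
\end{Definition}

\begin{Definition}
    Let $Q$ be a nonempty subset of $\{0, \dots, n\}$. Two rankings $d$ and
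    $d'$ are \emph{$Q$-close} if each maximal interval $J$ of
    $\{0, \dots, n\} \setminus Q$ satisfies the two following conditions:
    \begin{enumerate}[label = (C\arabic*)]
        \item \label{item:C1} The difference $d' - d$ is constant on $J$;
        \item \label{item:C2} For both $d$ and $d'$, each element of $Q$
        adjacent to $J$ has a smaller rank than all elements of $J$.
    \end{enumerate}
\end{Definition}

\begin{Lemma} \label{lem:Rankings}
    For some $H = O(\log n)$ and every sequence $X = (x_1, \dots, x_m)$, there
    are rankings $d_1, \dots, d_m$ and sets $U_1, \dots, U_{m - 1}$ such that
    $x_t$ is the leaf of least rank for $d_t$, the rankings $d_t$ and
    $d_{t + 1}$ are $U_t$-close, and $m + \sum_t |U_t| = O(\OPT(X) + n)$.
\end{Lemma}
\begin{proof}
    Take the execution given by Theorem~\ref{thm:Height}. Set $d_t(x_t) := 1$
    and $d_t(0) := 2$. For any other $y$, let $d_t(y)$ be $3$ plus the depth of
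    the key $y$ in $R_t$. This is a ranking. Indeed, on an interval avoiding
    $0$ and $x_t$, the minimum is attained only at the lowest common ancestor
    of its keys in $R_t$.

    Set $U_t := \{0\} \cup Q_t \cup Q_{t + 1}$. Both $Q_t$ and $Q_{t + 1}$ are
    top sets of $R_t$, and rearranging $Q_{t + 1}$ does not modify its pendant
    subtrees. Hence, $Q_t \cup Q_{t + 1}$ is a top set of both $R_t$ and
    $R_{t + 1}$, with the same pendant subtrees. A maximal interval $J$
    avoiding $U_t$ is the set of keys of one of these subtrees, and it contains
    neither $x_t$ nor $x_{t + 1}$. This gives~\ref{item:C1}. An element of
    $U_t$ adjacent to $J$ is either $0$ or, in both trees, an ancestor of that
    subtree. This gives~\ref{item:C2}. The last claim follows from
    $m \leq \sum_t |Q_t|$.
\end{proof}

\subsection{Left words and right words}

A \emph{forest} is a sequence of binary trees whose leaves, read from left to
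right, are $0, \dots, n$. Fix a forest and a ranking $d$. The \emph{champion}
of a subtree is its leaf of least rank. The champions of the two children of a
node $u$ have different ranks. The one of smaller rank is the \emph{winner} at
$u$, and the other one is the \emph{loser} at $u$. The nodes won by a leaf $y$
form a path, possibly empty, that ends at the parent of $y$.

\begin{Definition}
    The \emph{left word} (resp. \emph{right word}) of a leaf $y$ is the
    sequence, from top to bottom, of the losers at the nodes won by $y$ that
    lie to the left (resp. right) of $y$.
\end{Definition}

These words play the role of the height words of~\cite{Gir12}. The champion of
a tree of the forest is a letter of no word, and every other leaf occurs exactly
once as a letter. For example, consider
\begin{equation} \label{eq:Example}
    T := ((0 \wedge 1) \wedge (2 \wedge 3)) \wedge (4 \wedge 5),
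    \qquad (d(0), \dots, d(5)) := (2, 4, 3, 1, 4, 3).
\end{equation}
The left word of $3$ is $0.2$ and its right word is $5$. The right word of $0$
is $1$, the left word of $5$ is $4$, and all other words are empty.

\subsection{Accesses and words} \label{subsec:Access}

A \emph{link} replaces two consecutive trees $L$ and $R$ of a forest by
$L \wedge R$. Its only effect on words is to insert the loser at the beginning
of one of the two words of the winner.
\medskip

Let $T$ be a search tree whose champion is the leaf $x \geq 1$, and let $k$ be
the number of nodes of the search path of the key $x$. All these nodes are
ancestors of the leaf $x$, so they are won by $x$. Let $P_0, \dots, P_k$ be the
pendant subtrees from left to right, let $y_0, \dots, y_k$ be their champions,
and let $p$ be the index such that $y_p = x$. The left word of $x$ begins with
$y_0 y_1 \dots y_{p - 1}$, and its right word begins with
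$y_k y_{k - 1} \dots y_{p + 1}$. The rearrangement of the path into a tree $S$
can therefore be done in two stages.
\begin{itemize}
    \item Remove the path. This gives the forest $(P_0, \dots, P_k)$, deletes
    these two prefixes, and changes no other word.
    \item Perform one link for each node of $S$, children before parents.
\end{itemize}
In~\eqref{eq:Example}, the access to $3$ has $k = 3$ and
$(y_0, \dots, y_3) = (0, 2, 3, 5)$. Balancing the path yields
$((0 \wedge 1) \wedge 2) \wedge (3 \wedge (4 \wedge 5))$, where the right word
of $0$ has become $2.1$ and the left word of $3$ has become $0$.

\section{Competitiveness of the path-balance heuristic} \label{sec:Main}

\subsection{Construction of an invariant}

Fix $a \geq 1$ and $\gamma := 5a$. We use the following constants, which depend
only on $a$ and are not optimized:
\begin{equation} \label{eq:Constants}
    K := 20 \gamma^2, \quad
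    B := 5 (26 \gamma K)^2, \quad
    A := 6B + 26K, \quad
    C := A + 8B + 27K + 2.
\end{equation}
We also set
\begin{equation} \label{eq:Parameters}
    M := \lceil \log H \rceil, \qquad
    N := \lceil a \log(30aCM) \rceil, \qquad
    W := CMN.
\end{equation}
Note that $M \geq 2$ and $W = O(\log H \log \log H)$.

\subsubsection{Admissible labelings}

\begin{Definition}
    A \emph{labeling} gives each leaf $z$ three positive integers
    $\delta(z)$, $s(z)$ and $\mu(z)$. It is \emph{admissible} if, for all $z$,
    \begin{equation}
        \delta(z) \leq H \qquad \mbox{and} \qquad \mu(z) \leq s(z) \leq M.
    \end{equation}
    We write $g(z) := \lfloor \log \delta(z) \rfloor$, so that
    $0 \leq g(z) \leq M$.
\end{Definition}

Labels exist only in the analysis, and they change only during links. When a
link has winner $y$ and loser $z$, the labels of $z$ are replaced by
\begin{enumerate}[label = (L\arabic*)]
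    \item \label{item:L1} $\delta' := d(z) - d(y)$, so that $g(z)$ becomes
    $g' := \lfloor \log \delta' \rfloor$;
    \item \label{item:L2} $s' := \max\{1, g' - g(y)\}$;
    \item \label{item:L3} $\mu' := \min\{2 s(y), s'\}$.
\end{enumerate}
All other labels are kept. Since $1 \leq \delta' \leq H$ and
$1 \leq \mu' \leq s' \leq M$, admissibility is conserved.

The idea behind these rules is that a link between two letters of a common word
usually lowers $g(z)$, or divides $s(z)$ by a constant, or doubles $\mu(z)$.
This works when the two letters are labeled consistently, and we now measure how
far a word is from being consistent.

\subsubsection{The defect of a word}

Associate with each leaf $y$ a \emph{head vector} and a \emph{letter vector},
\begin{align}
    \Hd(y) & := \left(d(y),\; g(y),\; \sqrt{2 s(y)}\right), \\
    \Lt(y) & := \left(d(y) - \delta(y),\; g(y) - s(y),\; \sqrt{\mu(y)}\right).
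\end{align}
Their coordinates are written $\Lt_1(y)$, $\Lt_2(y)$, and so on. Rules
\ref{item:L1}--\ref{item:L3} give the loser the letter vector $\Hd(y)$, unless
the maximum in~\ref{item:L2} or the minimum in~\ref{item:L3} intervenes. We
compare vectors through the metric
\begin{equation}
    \rho(\xi, \eta) := W \cdot \mathbf{1}_{\xi_1 \ne \eta_1}
        + B\,|\xi_2 - \eta_2| + K\,|\xi_3 - \eta_3|.
\end{equation}
For an admissible labeling, second coordinates lie in $[-M, M]$ and third
coordinates lie in $[1, \sqrt{2M}] \subseteq [1, M]$. Hence, two head or letter
vectors satisfy
\begin{equation} \label{eq:Diameter}
    \rho(\xi, \eta) \leq (2B + K) M \quad \mbox{if $\xi_1 = \eta_1$},
    \qquad \mbox{and} \qquad
    \rho(\xi, \eta) \leq 2W \quad \mbox{in all cases.}
\end{equation}

\begin{Definition}
    Let $z_1 \dots z_r$ be one of the two words of a leaf $y$. The \emph{jump}
    of $z_1$ is $\rho(\Hd(y), \Lt(z_1))$, and the jump of $z_i$ is
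    $\rho(\Lt(z_{i - 1}), \Lt(z_i))$ for $i \geq 2$. The \emph{defect} of the
    word is the sum of the jumps of its letters.
\end{Definition}

\subsubsection{The potential}

The \emph{potential} of a forest, equipped with a ranking and an admissible
labeling, is
\begin{equation}
    \Phi := \sum_{z = 0}^n
        \left(A\,g(z) + 23K \sqrt{s(z)} - \ln \mu(z)\right)
        + \sum_{\mbox{\scriptsize words}} \mbox{defect}.
\end{equation}
Since $\ln \mu(z) \leq \ln s(z) \leq \sqrt{s(z)}$, we have $\Phi \geq 0$.

\subsection{Links and potential}

The next two lemmas bound the variation $\Delta$ of $\Phi$ during a link with
winner $y$ and loser $z$. Unprimed symbols refer to the state before the link,
and $\Hd'(z)$ and $\Lt'(z)$ are the new vectors of $z$.

\begin{Lemma} \label{lem:AnyLink}
    Every link satisfies
    \begin{equation} \label{eq:Link}
        \begin{split}
            \Delta \leq {} & A (g' - g(z))
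                + 23K \bigl(\sqrt{s'} - \sqrt{s(z)}\bigr)
                + \ln \frac{\mu(z)}{\mu'} \\
            & + 2 \rho(\Hd(y), \Lt'(z)) + 2 \rho(\Hd(z), \Hd'(z)).
        \end{split}
    \end{equation}
    In both distances, the first coordinates agree. Moreover,
    $\Delta \leq CM - \ln 2$.
\end{Lemma}
\begin{proof}
    Before the link, $z$ is a letter of no word. Relabeling it thus changes
    only its own term in $\Phi$ and the first jump of each of its two words. By
    the triangle inequality, each of these jumps grows by at most
    $\rho(\Hd(z), \Hd'(z))$. Next, $z$ is inserted at the beginning of a word
    of $y$. This creates the jump $\rho(\Hd(y), \Lt'(z))$ and raises the jump
    of the former first letter, if any, by at most the same amount. This
    proves~\eqref{eq:Link}.

    By~\ref{item:L1}, we have $\Lt'_1(z) = d(y) = \Hd_1(y)$, and
    $\Hd'_1(z) = d(z) = \Hd_1(z)$. Hence, by~\eqref{eq:Diameter},
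    $\Delta \leq (A + 23K + 1 + 4(2B + K)) M = (C - 1) M \leq CM - \ln 2$.
\end{proof}

\begin{Lemma} \label{lem:GoodLink}
    If $\Lt_1(y) = \Lt_1(z)$, then
    \begin{equation}
        \Delta \leq - \ln 2 + 26K \sqrt{|\Lt_2(z) - \Lt_2(y)|}
            + 2 \sqrt{|\Lt_3(z) - \Lt_3(y)|}.
    \end{equation}
\end{Lemma}
\begin{proof}
    Set $v := |\Lt_2(z) - \Lt_2(y)|$ and $w := |\Lt_3(z) - \Lt_3(y)|$. We
    follow the three labels in turn.
    \smallskip

    \noindent\underline{\bf Step 1:} The hypothesis gives
    $\delta' = \delta(z) - \delta(y) > 0$. Hence, $g(y) \leq g(z)$, and the
    integer $j := g(z) - g'$ is nonnegative. If $g(y) = g(z)$, then
    $\delta' < 2^{g(z) + 1} - 2^{g(z)} = 2^{g(z)}$. Therefore,
    \begin{equation} \label{eq:Drop}
        g(y) < g(z) \qquad \mbox{or} \qquad j \geq 1.
    \end{equation}

    \noindent\underline{\bf Step 2:} By~\eqref{eq:Drop}, both $1$ and
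    $g' - g(y)$ are at most $g(z) - g(y) + j$, and so is $s'$. Since
    $g(z) - g(y) = s(z) - s(y) + \Lt_2(z) - \Lt_2(y)$, we obtain
    \begin{equation} \label{eq:Slack}
        s' + s(y) \leq s(z) + v + j.
    \end{equation}
    If $g' > g(y)$, then $\Lt'_2(z) = g' - s' = g(y)$. Otherwise, $s' = 1$ and
    $g' \leq g(y) \leq g(z)$, so that $j \geq 1$ by~\eqref{eq:Drop}, and
    $0 < g(y) - \Lt'_2(z) = g(y) - g' + 1 \leq j + 1$. In both cases,
    \begin{equation} \label{eq:Second}
        |\Hd_2(y) - \Lt'_2(z)| \leq 2j.
    \end{equation}

    \noindent\underline{\bf Step 3:} Set
    \begin{equation}
        \sigma := \sqrt{s'} - \sqrt{s(z)}, \qquad
        \lambda := \sqrt{2 s(y)} - \sqrt{\mu'} \geq 0, \qquad
        e := \sqrt{v} + j.
    \end{equation}
    We claim that $\sqrt{s' + s(y)} - \sqrt{s'} \geq \lambda / 5$. This is clear
    if $\lambda = 0$. If $\lambda > 0$, then $s' < 2 s(y)$ by~\ref{item:L3}.
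    Since $t \mapsto \sqrt{t + s(y)} - \sqrt{t}$ is decreasing, we get
    \begin{equation}
        \sqrt{s' + s(y)} - \sqrt{s'}
        \geq \bigl(\sqrt{3} - \sqrt{2}\bigr) \sqrt{s(y)}
        \geq \frac{\sqrt{2 s(y)}}{5} \geq \frac{\lambda}{5}.
    \end{equation}
    On the other hand,~\eqref{eq:Slack} and $\sqrt{j} \leq j$ give
    $\sqrt{s' + s(y)} \leq \sqrt{s(z)} + e$. Thus,
    \begin{equation} \label{eq:Sigma}
        \sigma \leq e - \lambda / 5,
        \qquad \mbox{and consequently} \qquad
        |\sigma| \leq 2e - \sigma.
    \end{equation}
    We now use admissibility, in the form $2 \mu(y) \leq 2 s(y)$. Together with
    $\mu(y), \mu' \geq 1$ and $\ln(1 + t) \leq \min\{t, \sqrt{t}\}$, it gives
    \begin{equation} \label{eq:Gain}
        \begin{split}
            \ln \frac{\mu(z)}{\mu'}
            & \leq \ln \frac{\mu(z)}{\mu(y)} - \ln 2
                + \ln \frac{2 s(y)}{\mu'} \\
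            & \leq 2 \ln(1 + w) - \ln 2 + 2 \ln(1 + \lambda)
            \leq 2 \sqrt{w} - \ln 2 + 2 \lambda.
        \end{split}
    \end{equation}

    It remains to collect the terms. By~\eqref{eq:Second}
    and~\eqref{eq:Sigma},
    \begin{align}
        2 \rho(\Hd(y), \Lt'(z)) & \leq 4Bj + 2K\lambda, \\
        2 \rho(\Hd(z), \Hd'(z)) & = 2Bj + 2\sqrt{2}\,K |\sigma|
            \leq 2Bj + 3K (2e - \sigma).
    \end{align}
    Inserting these bounds and~\eqref{eq:Gain} into~\eqref{eq:Link}, and using
    $\sigma \leq e - \lambda/5$ once more, we find
    \begin{equation}
        \begin{split}
            \Delta
            & \leq (6B - A) j + 20K \sigma + 6Ke + (2K + 2) \lambda
                + 2 \sqrt{w} - \ln 2 \\
            & \leq (6B + 26K - A) j + (2 - 2K) \lambda + 26K \sqrt{v}
                + 2 \sqrt{w} - \ln 2.
        \end{split}
    \end{equation}
    The lemma follows from $A = 6B + 26K$ and $K \geq 1$.
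\end{proof}

\subsection{The main result}

Two kinds of events modify the potential: an access in the tree we analyze, and
a change of ranking. The next two propositions deal with one each.

\begin{Proposition} \label{prop:Access}
    Let $T$ be a search tree equipped with a ranking and an admissible
    labeling, and whose champion is the leaf $x \geq 1$. An $a$-balancing access
    to $x$ of cost $k$ increases $\Phi$ by at most $6W - k/3$.
\end{Proposition}
\begin{proof}
    We keep the notation of Section~\ref{subsec:Access}. Let $u_1, \dots, u_k$
    be the nodes of $S$ in infix order, so that $u_i$ lies between $P_{i - 1}$
    and $P_i$. Call $u_i$ \emph{central} if $i \in \{p, p + 1\}$. When $u_i$ is
    not central, $y_{i - 1}$ and $y_i$ are consecutive letters in one of the two
    deleted prefixes. In this case, using the labels before the access, give
    $u_i$ the weights
    \begin{equation}
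        v(u_i) := |\Lt_2(y_i) - \Lt_2(y_{i - 1})|, \qquad
        w(u_i) := |\Lt_3(y_i) - \Lt_3(y_{i - 1})|,
    \end{equation}
    and mark it if $\Lt_1(y_i) \ne \Lt_1(y_{i - 1})$. Central nodes are marked
    and have weights $0$. Let $V$ and $V'$ be the totals of $v$ and $w$, and let
    $b$ be the number of marked nodes that are not central.
    \smallskip

    Removing the path suppresses jumps whose sum is at least
    $Wb + BV + KV'$. Among the remaining jumps, it modifies only the first one
    in each of the two shortened words. By~\eqref{eq:Diameter}, this stage
    increases $\Phi$ by at most
    \begin{equation} \label{eq:Removal}
        4W - Wb - BV - KV'.
    \end{equation}

    Consider now the link at a node $u$ of $S$. Its winner $y$ and its loser $z$
    are champions of pendant subtrees grafted on $S_u$. Neither has lost an
    earlier link of this access, so both still have their initial labels. There
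    are two cases.
    \smallskip

    \noindent\underline{\bf Case 1:} If $S_u$ contains no marked node, then
    $\Lt_1(y) = \Lt_1(z)$. By the triangle inequality,
    $|\Lt_2(z) - \Lt_2(y)| \leq v(S_u)$ and
    $|\Lt_3(z) - \Lt_3(y)| \leq w(S_u)$. By Lemma~\ref{lem:GoodLink}, the link
    increases $\Phi$ by at most $-\ln 2 + 26K \sqrt{v(S_u)} + 2 \sqrt{w(S_u)}$.
    \smallskip

    \noindent\underline{\bf Case 2:} Otherwise, by Lemma~\ref{lem:AnyLink}, the
    link increases $\Phi$ by at most $-\ln 2 + CM$.
    \smallskip

    By Lemma~\ref{lem:Counting}, the $k$ links together increase $\Phi$ by at
    most
    \begin{equation} \label{eq:AllLinks}
        -k \ln 2 + 26 \gamma K \sqrt{kV} + 2 \gamma \sqrt{kV'}
            + CM \left((b + 2) N + 3ak\,2^{-N/a}\right).
    \end{equation}
    The inequality $\alpha \beta \leq \alpha^2/20 + 5\beta^2$
    and~\eqref{eq:Constants} give
    \begin{equation}
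        26 \gamma K \sqrt{kV} \leq \frac{k}{20} + BV
        \qquad \mbox{and} \qquad
        2 \gamma \sqrt{kV'} \leq \frac{k}{20} + KV'.
    \end{equation}
    By~\eqref{eq:Parameters}, the last term of~\eqref{eq:AllLinks} is at most
    $(b + 2) W + k/10$. Adding~\eqref{eq:Removal}, the total increase is at most
    $6W - (\ln 2 - 1/5) k \leq 6W - k/3$.
\end{proof}

\begin{Proposition} \label{prop:Rerank}
    Let $T$ be a search tree with an admissible labeling, and let $d$ and $d'$
    be $Q$-close rankings. Replacing $d$ by $d'$, while keeping $T$ and the
    labeling, increases $\Phi$ by at most $10 W |Q|$.
\end{Proposition}
\begin{proof}
    Only the jumps can change. Say that a subtree of $T$ is \emph{free} if none
    of its leaves belongs to $Q$. The leaves of a free subtree lie in a single
    maximal interval $J$ avoiding $Q$, so by~\ref{item:C1} its champion is the
    same for $d$ and $d'$. The champion of any other subtree belongs to $Q$, for
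    both rankings. Indeed, if such a subtree meets an interval $J$, it contains
    an element of $Q$ adjacent to $J$, and~\ref{item:C2} applies. We sort the
    nodes of $T$ according to their number of free children.
    \smallskip

    \noindent\underline{\bf Case 1:} The nodes with two free children are
    exactly the nodes won by leaves outside $Q$. The words of such a leaf $y$
    are the same for both rankings, and their letters lie in the same interval
    $J$ as $y$. By~\ref{item:C1}, all first coordinates involved move by the same
    amount, so the jumps of these letters do not change.
    \smallskip

    \noindent\underline{\bf Case 2:} The nodes with no free child are the
    branching points of the union of the paths from the root to $Q$. There are
    $|Q| - 1$ of them. Call their losers for $d'$ \emph{exceptional}.
    \smallskip

    \noindent\underline{\bf Case 3:} The nodes with exactly one free child form
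    disjoint maximal downward paths. Each path ends just above a node of Case~2
    or a leaf of $Q$, so there are at most $2|Q| - 1$ of them. Fix one. For each
    ranking, all its nodes have the same winner, and the losers are the champions
    of the free subtrees hanging from it. The subtrees hanging on its left cover
    an interval avoiding $Q$, hence contained in a single $J$. Thus, their
    champions form a factor of a left word, this factor is the same for both
    rankings, and by~\ref{item:C1} all its letters but the first keep their
    jumps. The same holds on the right. Call the first letter of each such factor
    \emph{exceptional}.
    \smallskip

    There are at most $|Q| - 1 + 2(2|Q| - 1) \leq 5|Q|$ exceptional letters, and
    by~\eqref{eq:Diameter} each has a jump of at most $2W$ for $d'$. Every other
    letter for $d'$ is also a letter for $d$, with the same jump.
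\end{proof}

\begin{Theorem} \label{thm:Main}
    Let $a \geq 1$. For every sequence $X$ of keys in $\{1, \dots, n\}$ and every
    initial tree, any $a$-balancing execution of $X$ has cost
    \begin{equation}
        O\bigl(\log \log n \cdot \log \log \log n \cdot (\OPT(X) + n)\bigr),
    \end{equation}
    where the implied constant depends only on $a$. In particular, the
    path-balance heuristic is
    $O(\log \log n \cdot \log \log \log n)$-competitive.
\end{Theorem}
\begin{proof}
    Take $H$, the rankings $d_t$ and the sets $U_t$ from
    Lemma~\ref{lem:Rankings}. Since $H = O(\log n)$, we have
    $W = O(\log \log n \cdot \log \log \log n)$. Equip the initial tree with
    $d_1$ and with the admissible labeling whose labels all equal $1$. There are
    $n$ letters, so the initial potential is at most $23K(n + 1) + 2Wn$.

    Let $k_t$ be the cost of the $t$-th access. We perform it under the ranking
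    $d_t$, for which $x_t$ is the champion, and if $t < m$ we then replace $d_t$
    by $d_{t + 1}$. The labeling stays admissible throughout, so the final
    potential is nonnegative. By Propositions~\ref{prop:Access}
    and~\ref{prop:Rerank},
    \begin{equation}
        \frac{1}{3} \sum_{t = 1}^m k_t
        \leq 23K(n + 1) + 2Wn + 6Wm + 10W \sum_{t = 1}^{m - 1} |U_t|.
    \end{equation}
    By Lemma~\ref{lem:Rankings}, the right-hand side is $O(W (\OPT(X) + n))$.
\end{proof}

\section{Other heuristics and other bounds} \label{sec:Other}

\subsection{Weakly balanced binary trees}

The height of an $a$-balanced tree is logarithmic in its size. A small enough
power of the size already gives a ratio polynomial in $\log \log n$.

\begin{Definition}
    Let $\theta > 2$ and $\kappa \geq 1$. A binary tree is
    \emph{$(\theta, \kappa)$-weakly balanced} if each of its subtrees of height
    $h$ has at least $h^\theta / \kappa$ leaves.
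\end{Definition}

\begin{Proposition}
    Any execution of $X$ that rearranges each search path into a
    $(\theta, \kappa)$-weakly balanced tree has cost
    $O\bigl((\log \log n)^{\theta / (\theta - 1)} (\OPT(X) + n)\bigr)$, where the
    implied constant depends only on $\theta$ and $\kappa$.
\end{Proposition}
\begin{proof}
    In the proof of Lemma~\ref{lem:Counting}, we now have
    $n_h \leq 2 \kappa k h^{-\theta}$. Hence,~\ref{item:Sqrt} holds with
    $\gamma := \sqrt{2\kappa} \sum_{h \geq 1} h^{-\theta/2}$,
    and~\ref{item:Anc} holds with the bound $bN + 2 \kappa k N^{1 - \theta}$.
    Keep~\eqref{eq:Constants} with this value of $\gamma$, and set
    $N := \lceil (20 \kappa CM)^{1/(\theta - 1)} \rceil$ and $W := CMN$. The last
    term of~\eqref{eq:AllLinks} becomes
    $CM((b + 2) N + 2 \kappa k N^{1 - \theta})$, which is again at most
    $(b + 2) W + k/10$. The rest of Section~\ref{sec:Main} is unchanged, and
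    $W = O(M^{\theta/(\theta - 1)})$.
\end{proof}

\subsection{Finger searches}

Theorem~\ref{thm:Main} transfers to path-balance, up to its ratio, any upper
bound known for any search tree algorithm. Here is an example.

\begin{Corollary}
    From any initial tree, the path-balance heuristic serves
    $(x_1, \dots, x_m)$ at cost
    \begin{equation}
        O\Bigl(\log \log n \cdot \log \log \log n \cdot
            \Bigl(n + \sum_{t = 2}^m \log\bigl(2 + |x_t - x_{t - 1}|\bigr)
            \Bigr)\Bigr).
    \end{equation}
\end{Corollary}
\begin{proof}
    By the dynamic finger theorem~\cite{Col00}, splay trees serve this sequence
    at cost $O(n + \sum_t \log(2 + |x_t - x_{t - 1}|))$. This bounds $\OPT(X)$,
    and Theorem~\ref{thm:Main} applies.
\end{proof}

\end{document}
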